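# Local quasiconvexity and conformal dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all finitely generated subgroups of a cubulated word hyperbolic group are quasiconvex if and only if its boundary has conformal dimension less than two. It follows that every finitely generated group quasi-isometric to a cubulated locally quasiconvex hyperbolic group is locally quasiconvex. We also prove the strengthened Hanna Neumann inequality in all torsion-free cubulated locally quasiconvex hyperbolic groups. Applications to one-relator groups and to $\mathbb Q$-completions are given.

## 0. Introduction

A finitely generated subgroup of a word hyperbolic group is *quasiconvex* exactly when its own word metric is comparable with the ambient one. We study the groups in which this always happens, using the terminology of I. Kapovich [19].

**Definition.** A word hyperbolic group has *property (Q)*, or is *locally quasiconvex*, if all its finitely generated subgroups are quasiconvex. It is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex.

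By Agol's theorem [1], cubulated hyperbolic groups are virtually special. The following is known about property (Q).

1. It holds for free groups and hyperbolic surface groups, and it passes to hyperbolic amalgams over virtually cyclic subgroups [19].
2. It holds for many small cancellation groups, by the perimeter method of McCammond and Wise [24].
3. Linton [22] determined which one-relator groups and which mapping tori of free groups have it.
4. A cubulated group with property (Q) is virtually free-by-cyclic, where the free kernel may have infinite rank. This is proved in Linton's appendix to [11].

The definition refers to all subgroups, and a quasi-isometry need not respect subgroups. We show that property (Q) can nevertheless be read off from one quasi-isometry invariant. The (Ahlfors regular) *conformal dimension* $\operatorname{Confdim}\partial G$ is the infimum of the Hausdorff dimensions of Ahlfors regular metrics on $\partial G$ that are quasisymmetric to a visual metric. For elementary groups we take it to be zero.

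**Theorem A.** *A cubulated word hyperbolic group $G$ has property (Q) if and only if*
$$\operatorname{Confdim}\partial G<2.$$
*The "if" part holds for every word hyperbolic group.*

The threshold is familiar from Kleinian groups. A finitely generated discrete subgroup of $PSL_2(\mathbb C)$ of infinite covolume is geometrically finite exactly when its limit set has Hausdorff dimension less than two; see Bishop and Jones [4]. In higher dimensions, Shalom [26] showed that the same bound restricts the finitely generated normal subgroups of a geometrically finite group. Theorem A also explains the resemblance between Kapovich's amalgamation theorem and the theorem of Carrasco and Mackay [10] on the conformal dimension of groups that split over virtually cyclic subgroups.

In a group with property (Q), the intersection of two finitely generated subgroups is finitely generated. Our second theorem gives the sharp quantitative form of this fact. Write $\bar\chi(W)=\max\{-\chi(W),0\}$, so that $\bar\chi(W)=\operatorname{rk}W-1$ for a nontrivial free group $W$.

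**Theorem B.** *Let $G$ be a torsion-free cubulated group with property (Q), and let $U,V\le G$ be finitely generated. Then*
$$\sum_{VgU\in V\backslash G/U}\bar\chi(V\cap gUg^{-1})\le\bar\chi(U)\,\bar\chi(V).$$

For free groups this is the strengthened Hanna Neumann conjecture, proved by Friedman [13] and Mineyev [25]. It was later established for surface groups [2], and for limit groups and many graphs of free groups with cyclic edge groups; see [12] and the references there. Lazarovich and Munro [20] recently bounded the rank of an intersection of torsion-free locally quasiconvex subgroups by a function of their ranks and of the ambient hyperbolic group.

**Corollary 1.** *A finitely generated group quasi-isometric to a cubulated group with property (Q) has property (Q).*

The *primitivity rank* $\pi(w)$ of an element $w$ of a free group is the least rank of a subgroup containing $w$ as a non-primitive element. It is $\infty$ if there is no such subgroup.

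**Corollary 2.** *Let $G=\langle x_1,\dots,x_n\mid w\rangle$ with $w\ne1$. Then $G$ is word hyperbolic with $\operatorname{Confdim}\partial G<2$ if and only if $\pi(w)\ne2$. In particular, the condition $\pi(w)=2$ is a quasi-isometry invariant among one-relator groups. If $\pi(w)\ge3$, then $G$ satisfies the inequality of Theorem B.*

**Corollary 3.** *Let $G$ be as in Theorem B. Then the inequality of Theorem B holds for finitely generated subgroups of the tensor completion $G^{\mathbb Q}$.*

The Howson property of $G^{\mathbb Q}$ was proved in [19].

We do not remove the cubulation hypothesis from the "only if" part of Theorem A. It enters that proof only through (4), and we know of no group with property (Q) that fails it.

The topology of the boundary alone does not detect property (Q). For $p\ge5$ and $q\ge3$, let $G_{p,q}$ be the graph product of copies of $\mathbb Z/q$ over a cycle of length $p$. These groups are hyperbolic and cubulated, and all have the Menger curve as boundary. Bourdon [5] computed
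$$\operatorname{Confdim}\partial G_{p,q}=1+\frac{\log(q-1)}{\operatorname{arccosh}\frac{p-2}{2}}.$$
In this family Theorem A says that property (Q) holds precisely when $q\le p-2$.

## 1. Dirichlet functions on a free-by-cyclic group

### Notation

Let $W$ be a group with a finite generating set $S$. For $u\colon W\to\mathbb C$ put
$$(R_gu)(x)=u(xg),\qquad (L_gu)(x)=u(g^{-1}x),\qquad \partial_gu=R_gu-u.$$
The *energy* of $u$ is $\mathcal E(u)=\sum_{s\in S}\|\partial_su\|_2^2$. Functions of finite energy are called *Dirichlet functions*, and they form a space $D(W)$. Changing $S$ changes the energy by a bounded factor.

**Definition 1.1.** A finitely generated subgroup $W$ of a finitely generated group $G$ has the *approximate extension property* if for every $f\in D(W)$ and $\varepsilon>0$ there is $u\in D(G)$ with $\mathcal E(u|_W-f)<\varepsilon$.

Suppose $W$ lies in a countable group $\Gamma$. Let $Z(W,\Gamma)$ be the space of *cocycles*, that is, maps $c\colon W\to\ell^2\Gamma$ with $c(gh)=c(g)+R_gc(h)$. Evaluation on $S$ identifies it with a closed subspace of $(\ell^2\Gamma)^S$ that is invariant under left translations. Let $\bar H(W,\Gamma)$ be its quotient by the closure of the *coboundaries* $g\mapsto\partial_gv$, $v\in\ell^2\Gamma$.

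Every $c\in Z(W,W)$ has the form $c(g)=\partial_gu$, where $u(g)=c(g)(1)$. Thus $Z(W,W)$ is $D(W)$ modulo constants. The space $Z(W,\Gamma)$ is the orthogonal sum of left translates of $Z(W,W)$, one for each coset $\gamma W$.

We use the basic properties of von Neumann dimension [23]. A closed invariant subspace of $(\ell^2\Gamma)^n$ with orthogonal projection $P$ has dimension $\sum_i\|P\delta_i\|^2$, where $\delta_i$ is the unit mass at $1$ in the $i$-th coordinate. Only the zero subspace has dimension zero. For a bounded equivariant map, the dimensions of the kernel and of the closure of the image add up to the dimension of the source. The dimension of $\bar H(W,\Gamma)$ is the first $\ell^2$-Betti number of $W$, which we denote by $b(W)$. If $W$ is infinite, then $\dim Z(W,\Gamma)=b(W)+1$.

### The splitting

For the rest of this section, $G=\mathbb F\rtimes\langle t\rangle$ has property (Q), $\mathbb F$ is free, and $t$ has infinite order. In particular $G$ is torsion-free.

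Since $G$ is finitely presented, it is an HNN extension with stable letter $t$, a finitely generated base $F\le\mathbb F$, and finitely generated associated subgroups [3]. Put $F_i=t^iFt^{-i}$ and $E=F_0\cap F_1$. Then
$$\mathbb F=\cdots *F_{-1}*_{t^{-1}Et}F_0*_EF_1*\cdots\tag{1}$$
is the amalgam of the groups $F_i$ along a line.

The Bass–Serre tree $T$ of $G$ has vertices $gF$, and an edge $gE$ joining $gF$ to $gtF$. If $g\in\mathbb Ft^i$, we say that this vertex and this edge have *level* $i$. The group $\mathbb F$ preserves levels.

The subgroup $E$ is quasiconvex, so it has finite height [14]. Hence there is $\kappa\ge1$ such that no nontrivial element fixes a segment of $T$ with more than $\kappa$ edges. That is, the action is *$\kappa$-acylindrical*.

**Lemma 1.2.** *For every $r$ there is $\ell(r)$ with the following property. If $L\le\mathbb F$ has rank at most $r$, then the edges of $T$ with nontrivial stabilizer in $L$ occupy at most $\ell(r)$ levels.*

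*Proof.* If $L$ fixes a vertex, all such edges lie within distance $\kappa$ of it. Otherwise let $T_L$ be the minimal $L$-invariant subtree. Call a vertex of $T_L$ *redundant* if its image in the quotient graph of groups has valence two and both adjacent edge groups equal the vertex group.

An element of $L$ that fixes an edge of $T$ also fixes a vertex of $T_L$, by projection. If that vertex is redundant, the element fixes both its neighbours in $T_L$.

If all vertices are redundant, such an element therefore fixes a line and is trivial. Otherwise erase the redundant vertices. Weidmann's theorem [28] bounds the number of edges of a minimal $\kappa$-acylindrical graph of groups without redundant vertices in terms of $\kappa$ and the rank of its fundamental group. So the remaining vertices occupy boundedly many levels. A nontrivial element of $L$ that fixes an edge $e$ fixes one of these vertices, and $e$ lies within distance $\kappa$ of it. ∎

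**Lemma 1.3.** *Let $K$ be a free factor of $\mathbb F$ of finite rank $k$, and put $K_i=t^iKt^{-i}$. If $N$ is large, every finitely generated $L\le\mathbb F$ containing $K_{-N}$, $K_0$ and $K_N$ has rank at least $3k$.*

*Proof.* Choose $m$ with $K\le\langle F_{-m},\dots,F_m\rangle$, and take $N>2m+\ell(3k)$. Suppose that $\operatorname{rk}L<3k$. By Lemma 1.2 there are levels
$$p\in[-N+m,-m-1],\qquad q\in[m,N-m-1]$$
at which all edges have trivial stabilizer in $L$. Collapse all edges of other levels. Then $L$ acts on the resulting tree with trivial edge stabilizers.

The groups $K_{-N},K_0,K_N$ fix the images of $t^{-N}F,F,t^NF$, respectively. These three vertices lie in different $L$-orbits, because $L$ preserves levels. By Bass–Serre theory and Grushko's theorem, $\operatorname{rk}L$ is at least the sum of the ranks of their stabilizers. Each $K_i$ is a retract of $\mathbb F$, so each of these stabilizers has rank at least $k$. This is a contradiction. ∎

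### Extending Dirichlet functions

A finitely generated subgroup $H$ of a free group $F'$ of finite rank is *compressed* if it lies in no subgroup of smaller rank. Jaikin-Zapirain [17, Corollary 1.2] proved that compressed subgroups are $L^2$-independent. This means that the matrix of Fox derivatives of a basis of $H$ with respect to a basis of $F'$ has von Neumann rank $\operatorname{rk}H$. Equivalently,
$$\text{the restriction map } Z(F',F')\to Z(H,F')\text{ has dense image.}\tag{2}$$

**Proposition A.** *Every finitely generated free factor $K$ of $\mathbb F$ that contains $F$ has the approximate extension property in $G$.*

*Proof.* Take $N$ as in Lemma 1.3. The group $H=\langle K_{-N},K_0,K_N\rangle$ has rank exactly $3k$, so it is the free product of these three subgroups. Choose a free factor $F'$ of $\mathbb F$ of finite rank $n$ containing $H$ and $F_{-N},\dots,F_N$. By Lemma 1.3, $H$ is compressed in $F'$. By (2), the restriction map
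$$Z(F',F')\longrightarrow Z(K_{-N},F')\oplus Z(K,F')\oplus Z(K_N,F')$$
has dense image.

The kernel of this map has dimension $n-3k$. The space $Z_0$ of cocycles vanishing on $K_{-N}$ and $K_N$ has dimension $n-2k$. So the closure of the image of $Z_0$ in $Z(K,F')$ has dimension $k$, and it is the whole space.

Given $f\in D(K)$, we may therefore choose $c\in Z_0$ whose restriction to $K$ is as close as we like to the cocycle $g\mapsto\partial_gf\in\ell^2K\subset\ell^2F'$. Note that $c$ vanishes on $F_{-N}$ and $F_N$. By (1), there is a cocycle $c'\colon\mathbb F\to\ell^2\mathbb F$ that equals $c$ on $F_i$ for $|i|\le N$ and vanishes on $F_i$ for $|i|\ge N$. Define
$$u(xt^i)=c'(x)(1)\qquad(x\in\mathbb F,\ i\in\mathbb Z).$$
Then $\partial_tu=0$. For $s\in F$ we have $(\partial_su)(xt^i)=c'(t^ist^{-i})(x)$, and so
$$\|\partial_su\|_2^2=\sum_{|i|<N}\|c(t^ist^{-i})\|_2^2<\infty.$$
Thus $u\in D(G)$. For $g\in K$, the function $\partial_g(u|_K)$ is the restriction of $c(g)$ to $K$. Hence $\mathcal E(u|_K-f)$ is as small as we like. ∎

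## 2. Modulus of curves in the boundary

In this section $G$ is as in Section 1 and is also one-ended. Then $\partial G$ is connected and locally connected [27], hence arcwise connected.

Generate $G$ by $t$ and a finite generating set of $F$, and write $|g|$ for word length. Fix a visual metric $d_\infty$ of diameter $1$, with $d_\infty(\xi,\eta)$ comparable to $2^{-a(\xi|\eta)}$ for some $a>0$. Here $(\xi|\eta)$ is the Gromov product at $1$. The limit set of $X\subset G$ is denoted by $\Lambda X$. The letter $C$ denotes constants whose value may change from line to line.

Cocycles on amalgams were used to bound conformal dimension by Bourdon and Kleiner [7]. Proposition A gives only approximate boundary values, and the functions it produces need not be continuous at infinity. We absorb the error in a recursion between scales. Recursions of a similar kind appear in [6].

### Facts about modulus

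For $k\ge0$, let $\mathcal U_k$ be the cover of $\partial G$ by the open balls of radius $2^{-k}$ centred at a maximal $2^{-k}$-separated set. For a weight $\rho\colon\mathcal U_k\to[0,\infty)$ and a curve $\gamma$, put
$$\ell_\rho(\gamma)=\sum_{B\cap\gamma\ne\emptyset}\rho(B).$$
The weight is *admissible* for a family of curves if $\ell_\rho\ge1$ on the family. The *$p$-modulus* of the family at scale $k$ is the minimum of $\sum\rho(B)^p$ over admissible weights. An optimal weight is at most $1$, so the modulus is nonincreasing in $p$.

We need two known facts.

**(M1)** The space $\partial G$ is doubling. There is $L_0$ such that every ball of radius $r\le1$, with metric $d_\infty/r$, has an $L_0$-bi-Lipschitz embedding in $\partial G$ [6, §3].

**(M2)** Let $Q=\operatorname{Confdim}\partial G$. For all sufficiently small $d_0>0$, the $Q$-modulus at scale $k$ of the curves of diameter at least $d_0$ is bounded away from zero as $k\to\infty$.

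Bourdon and Kleiner prove (M2) with $Q$ equal to the critical exponent of the modulus [6, §1.3 and §3]. That this exponent equals the conformal dimension is due to Keith and Kleiner and to Carrasco Piaggio [9].

Fix such a $d_0\le1/(4L_0)$. Let $M_k$ be the $2$-modulus at scale $k$ of the curves of diameter at least $d_0$. By (M2),
$$M_k\to0\quad\Longrightarrow\quad\operatorname{Confdim}\partial G<2.\tag{3}$$

**Lemma 2.1.** *Let $A\ge1$. Let $\mathcal C(z,j)$ be the family of curves in $B(z,A2^{-j})$ of diameter at least $2^{-j}/A$. For $0\le j\le k$, its $2$-modulus at scale $k$ is at most $CM_{k-j}$, where $C$ is independent of $z,j,k$.*

*Proof.* Put $r=2^{-j}/(2A)$, and cover $B(z,A2^{-j})$ by boundedly many balls $B(z_i,r/4)$. Each curve of the family has a subcurve of diameter at least $r/4$ in some $B(z_i,r)$. The embedding $\phi_i$ of this ball given by (M1) takes the subcurve to a curve of diameter at least $d_0$.

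Let $\rho$ realize $M_{k-j}$. Give $B\in\mathcal U_k$ the sum of the weights $\rho(B')$ over all pairs $(i,B')$ such that $B'$ meets $\phi_i(B\cap B(z_i,r))$. This weight is admissible. By doubling, each $B$ is related to boundedly many $B'$, and conversely. The Cauchy–Schwarz inequality gives the bound. ∎

### A free subgroup that meets every long curve

**Lemma 2.2.** *There are $\theta>0$ and a finitely generated free factor $K\ge F$ of $\mathbb F$ such that every continuum in $\partial G$ of diameter at least $d_0$ contains two points of $\Lambda K$ at distance at least $\theta$.*

*Proof.* The map $\tau(g)=gF$ from $G$ to $T$ is $1$-Lipschitz. An edge $e=gE$ of $T$ divides $G$ into two sides, and every path in the Cayley graph from one side to the other meets the coset $gE$. Put $\Lambda_e=\Lambda(gE)$. This is also the limit set of the stabilizer $gEg^{-1}\le\mathbb F$.

Geodesics between elements sufficiently close to a boundary point outside $\Lambda_e$ avoid $gE$. Hence the two sides divide $\partial G\setminus\Lambda_e$ into two disjoint open sets. A continuum that meets both of them must meet $\Lambda_e$.

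Let $\gamma$ be a continuum with more than one point. The countably many sets $\Lambda(gF)$ are compact and totally disconnected, since $F$ is free and quasiconvex. By the countable sum theorem of dimension theory, their union with any one further point is zero-dimensional. So $\gamma$ contains distinct points $\xi,\eta$ lying in none of these sets.

Let $\sigma$ be a geodesic line from $\xi$ to $\eta$. The path $\tau\circ\sigma$ visits each vertex of $T$ finitely often, so each of its halves converges to an end of $T$. Suppose the two ends were equal. Then both halves would cross edges $gE$ arbitrarily far from $\tau(\sigma(0))$. By quasiconvexity of $E$, the point $\sigma(0)$ would be uniformly close to all these cosets. This is impossible because $\tau$ is Lipschitz.

Thus the ends differ, and every edge of the line joining them has $\xi$ and $\eta$ on opposite sides. Choose two such edges $e,e'$ more than $\kappa$ apart. Their stabilizers are quasiconvex and intersect trivially, so $\Lambda_e\cap\Lambda_{e'}=\emptyset$ [14]. Every continuum sufficiently close to $\gamma$ in the Hausdorff metric meets both sides of $e$ and both sides of $e'$. It therefore meets $\Lambda_e$ and $\Lambda_{e'}$.

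The continua of diameter at least $d_0$ form a compact set in the Hausdorff metric, so finitely many pairs $(e,e')$ serve for all of them. Let $\theta$ be the least of the distances between $\Lambda_e$ and $\Lambda_{e'}$ for these pairs. Take $K$ to contain $F$ and the stabilizers of all these edges. ∎

### The recursion

**Proposition B.** *A one-ended group $G=\mathbb F\rtimes\mathbb Z$ with property (Q) satisfies $\operatorname{Confdim}\partial G<2$.*

*Proof.* Take $K$ and $\theta$ from Lemma 2.2, and let $Y$ be the Cayley tree of $K$ for a free basis. Since $K$ is quasiconvex, the ends of $Y$ are identified with $\Lambda K$, and rays in $Y$ are uniform quasigeodesics in $G$.

Choose $n_0$ so that two ends with the same initial segment of length $n_0$ are less than $\theta$ apart. Assign distinct multiples of $3$ to the reduced words of length $n_0$. Define $f(x)$ to be the number assigned to the initial segment of $x$, and put $f=0$ on shorter words. Then $f\in D(K)$, since it changes along only finitely many edges.

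By Proposition A, there is a real-valued $u\in D(G)$ such that $w=u|_K-f$ has arbitrarily small energy. Adding a constant, we arrange that $w(1)=0$. For an edge $e$ of $Y$, let $w_e$ be the absolute value of the difference of $w$ along $e$. *The constants below do not depend on $u$ or $k$.*

For an edge $e$ of $Y$, put $j(e)=\lfloor a|x|\rfloor$, where $x$ is the endpoint nearer to $1$ in $Y$ and $|x|$ is its length in $G$. Choose an end $z(e)$ beyond $e$. Since rays are uniform quasigeodesics, the following hold for the ray from $1$ to any $\xi\in\Lambda K$.

- Each value of $j(e)$ occurs at most $C$ times on the ray.
- Every edge $e$ of the ray satisfies $d_\infty(z(e),\xi)\le C2^{-j(e)}$.

Let $k$ be large, and let $x_\xi$ be the first vertex of this ray with $a|x_\xi|\ge k$. A curve $\gamma$ of diameter at least $d_0$ contains points $\xi,\eta\in\Lambda K$ with $|f(x_\xi)-f(x_\eta)|\ge3$. After interchanging $\xi$ and $\eta$ if necessary, we have
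$$|u(x_\xi)-u(x_\eta)|\ge1\qquad\text{or}\qquad|w(x_\xi)|\ge1.$$
We construct a weight on $\mathcal U_k$ for each alternative.

**Case 1.** Suppose $|u(x_\xi)-u(x_\eta)|\ge1$.

For $B\in\mathcal U_k$, let $g_B$ be the vertex of length $\lceil k/a\rceil$ on a geodesic ray from $1$ to the centre of $B$. There is a constant $R$ such that $g_{B'}$ is within $R$ of $g_B$ whenever $B'$ meets $B$, and $x_\zeta$ is within $R$ of $g_B$ whenever $\zeta\in B\cap\Lambda K$. Let $\rho_0(B)$ be the oscillation of $u$ on the closed $R$-ball about $g_B$.

The balls meeting $\gamma$ contain a chain of distinct balls from $\xi$ to $\eta$. Summing along it gives $\ell_{\rho_0}(\gamma)\ge1$. By doubling, the map $B\mapsto g_B$ has fibres of bounded size. Since $u$ has finite energy,
$$\|\rho_0\|_2^2\longrightarrow0\quad\text{as }k\to\infty.\tag{4}$$

**Case 2.** Suppose $|w(x_\xi)|\ge1$.

For $0\le j<k$, choose a subcurve $\gamma_j$ of $\gamma$ that lies in the annulus
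$$\{\zeta:\ d_02^{-j-2}\le d_\infty(\zeta,\xi)\le d_02^{-j-1}\}$$
and joins its two bounding spheres. A ball of $\mathcal U_k$ meets at most $C$ of these annuli. For a suitable fixed $A$, we have $\gamma_j\in\mathcal C(z(e),j)$ for every edge $e$ of the ray to $\xi$ with $j(e)=j$.

For each edge $e$ of $Y$ with $j(e)<k$, let $\rho_e$ realize the $2$-modulus of $\mathcal C(z(e),j(e))$ at scale $k$. Put
$$\rho_1=\max_{j(e)<k}w_e\rho_e.$$
This weight does not depend on $\gamma$. For $e$ in the segment $[1,x_\xi]$ of $Y$ we have $\ell_{\rho_1}(\gamma_{j(e)})\ge w_e$. Therefore
$$1\le\sum_{e\subset[1,x_\xi]}w_e\le C\sum_{j<k}\ell_{\rho_1}(\gamma_j)\le C\,\ell_{\rho_1}(\gamma).$$
Moreover, Lemma 2.1 gives
$$\|\rho_1\|_2^2\le C\sum_{j(e)<k}w_e^2\,M_{k-j(e)}.\tag{5}$$

Together the two cases show that $\rho_0+C\rho_1$ is admissible for all curves of diameter at least $d_0$. By (4) and (5), for all large $k$,
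$$M_k\le\varepsilon_k+\sum_{j=0}^{k-1}c_jM_{k-j},\qquad c_j=C\sum_{j(e)=j}w_e^2,\qquad\varepsilon_k\to0.\tag{6}$$
As $C$ is independent of $u$, we may choose $u$ so that $\sum_jc_j\le1/2$.

Then $M_k\le\varepsilon_k+\frac12\max_{i\le k}M_i$ for large $k$, so the sequence $M_k$ is bounded. Since $(c_j)$ is summable, (6) now gives $\limsup M_k\le\frac12\limsup M_k$. Hence $M_k\to0$, and (3) completes the proof. ∎

## 3. Groups of conformal dimension less than two

In this section $G$ is any non-elementary word hyperbolic group with $\operatorname{Confdim}\partial G<2$. Let $S$ be a finite symmetric generating set, let $d$ be the word metric, and put $\bar G=G\cup\partial G$. We choose $d_\infty$ and $a$ as in Section 2.

### Cut-off functions

The following construction of Dirichlet functions from Lipschitz functions is standard; see [8].

**Lemma 3.1.** *Let $P,P'$ be disjoint closed subsets of $\bar G$. There is $\psi\colon G\to[0,1]$, equal to $1$ on $P\cap G$ and to $0$ on $P'\cap G$, such that for some $C,\beta>0$ and all $n\ge0$,*
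$$\sum_{|g|\ge n}\ \sum_{s\in S}|\psi(gs)-\psi(g)|^2\le Ce^{-2\beta n}.\tag{7}$$

*Proof.* Let $d'$ be an Ahlfors $q$-regular metric quasisymmetric to $d_\infty$, with $q<2$. For each $g$ choose $z(g)\in\partial G$ with $(g|z(g))\ge|g|-C$. Let $B_g$ be the $d_\infty$-ball about $z(g)$ of radius $C2^{-a|g|}$, with $C$ so large that it contains all the points $z(gs)$. Let $r_g$ be its $d'$-diameter.

The balls $B_g$ with $|g|=n$ have uniformly bounded overlap. By quasisymmetry, $B_g$ contains a $d'$-ball of radius $r_g/C$. Ahlfors regularity gives $\sum_{|g|=n}r_g^q\le C$. A quasisymmetric map of a compact uniformly perfect space is Hölder [15, Chapter 11], so $\max_{|g|=n}r_g$ decays exponentially. Since $q<2$, so does $\sum_{|g|=n}r_g^2$.

Choose a $d'$-Lipschitz function $\varphi\colon\partial G\to[0,1]$ equal to $1$ near $P\cap\partial G$ and to $0$ near $P'\cap\partial G$. Then $\varphi\circ z$ satisfies (7). It has the required values at all but finitely many elements, and we correct it there. ∎

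### Subgroups

**Lemma 3.2.** *The group $G$ has property (Q).*

*Proof.* Suppose that a finitely generated subgroup $H$ is not quasiconvex. Put $\Delta(g)=d(g,H)$, and let $p(g)\in H$ be a point nearest to $g$.

The distances $d(p(g),p(gs))$, for $g\in G$ and $s\in S$, are unbounded. Otherwise, projecting a geodesic would express each $h\in H$ as a product of $|h|$ elements of a fixed finite subset of $H$, and $H$ would be undistorted. After translating by elements of $H$, we obtain adjacent vertices $g_i,g_i'$ that have $1$ and $h_i$, respectively, as nearest points in $H$, where $n_i=|h_i|\to\infty$.

Let $\sigma_i$ be a geodesic from $1$ to $h_i$. It lies uniformly close to $[1,g_i]\cup[h_i,g_i']$. On the first of these segments $\Delta$ is the distance to $1$, and on the second it is the distance to $h_i$. Hence
$$\bigl|\Delta(\sigma_i(m))-\min\{m,n_i-m\}\bigr|\le C\qquad(0\le m\le n_i).\tag{8}$$

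Put $o_i=\sigma_i(\lfloor n_i/2\rfloor)$. Along a subsequence, $o_i^{-1}$ and $o_i^{-1}h_i$ converge to distinct boundary points. Apply Lemma 3.1 to disjoint closed neighbourhoods of these points, and discard finitely many indices. We obtain one function $\psi$ such that the functions $u_i(h)=\psi(o_i^{-1}h)$ belong to $D(H)$ and satisfy
$$u_i(h_i)-u_i(1)=1.$$

For fixed $i,j,m$, the elements $o_i^{-1}h\sigma_j(m)$, $h\in H$, are distinct and have length at least $|\Delta(o_i)-\Delta(\sigma_j(m))|$. Write $u_i(hh_j)-u_i(h)$ as a sum of increments of $\psi$ along $o_i^{-1}h\sigma_j$. The triangle inequality in $\ell^2H$ and (7) give
$$\|\partial_{h_j}u_i\|_2\le C\sum_{m=0}^{n_j-1}e^{-\beta|\Delta(o_i)-\Delta(\sigma_j(m))|}.$$
By (8), the right side is bounded independently of $i$ and $j$. For fixed $j$ it tends to zero as $i\to\infty$. After passing to a further subsequence, we may assume that $\sum_{j<i}\|\partial_{h_j}u_i\|_2^2\le1$ for every $i$.

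Let $X_N\subset(\ell^2H)^N$ be the closure of the image of $Z(H,H)$ under $c\mapsto(c(h_1),\dots,c(h_N))$. Then $\dim X_N\le\operatorname{rk}H$. For $i\le N$, the vector $v_i=(\partial_{h_j}u_i)_{j\le N}$ lies in $X_N$ and satisfies
$$\langle v_i,\delta_i\rangle=1,\qquad\|v_i\|^2\le C(N-i+1).$$
The projection of $\delta_i$ to $X_N$ thus has norm at least $1/\|v_i\|$. Consequently
$$\operatorname{rk}H\ge\dim X_N\ge\frac1C\sum_{i=1}^N\frac1{N-i+1}.$$
This is false for large $N$. ∎

**Proposition C.** *Every finitely generated subgroup $U\le G$ has the approximate extension property.*

*Proof.* We may assume that $U$ is infinite. By Lemma 3.2, $U$ is word hyperbolic and $U\cup\partial U$ embeds in $\bar G$. In this proof, lengths, balls, geodesics and Gromov products are those of $U$. Choose $\delta$ so that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ always holds, and fix an integer $R>2\delta$.

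**Step 1.** We construct bump functions of uniformly bounded energy. For $v\in U$ with $|v|=R$, consider the sets
$$\{y\in U:(v|y)=0\},\qquad\{y\in U:(v|y)\ge R-\delta\}.$$
They are disjoint, and Gromov products between them are at most $\delta$. So their closures in $\bar G$ are disjoint. Lemma 3.1 gives $\varphi_v\in D(G)$, with values in $[0,1]$, equal to $1$ on the first set and to $0$ on the second.

Let $n>R$. For $x\in U$ with $|x|=n$, let $v$ be the vertex of length $R$ on a geodesic from $1$ to $x^{-1}$, and put $\psi_x(g)=\varphi_v(x^{-1}g)$. There are only finitely many $v$, so the energies of the functions $\psi_x|_U$ are uniformly bounded. For $y\in U$ we have
$$\psi_x(y)=1\ \text{ if }(1|y)_x=0,\qquad\psi_x(y)=0\ \text{ if }(1|y)_x\ge R.$$

Suppose $|y|\ge n$, and let $y_n$ be the vertex of length $n$ on a geodesic from $1$ to $y$. Then $\psi_{y_n}(y)=1$. If $\psi_x$ is nonzero at $y$ or at a neighbour of $y$, then $(x|y)\ge n-R-1$. Such an $x$ lies within $R_1=2(R+1+\delta)$ of $y_n$.

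**Step 2.** Let $f\in D(U)$. Put $u_n(g)=f(g)$ if $g\in U$ and $|g|<n$. For all other $g\in G$, put
$$u_n(g)=\frac{\sum_{|x|=n}f(x)\psi_x(g)}{\max\{1,\sum_{|x|=n}\psi_x(g)\}}.$$
Outside a finite set, $u_n$ is a Lipschitz function of finitely many Dirichlet functions. So $u_n\in D(G)$.

Let $\omega_x$ be the oscillation of $f$ on the closed ball of radius $2R_1$ about $x$. If $y,y'\in U$ are adjacent and have length at least $n$, then $u_n(y)$ and $u_n(y')$ are both averages of values of $f$ within $R_1$ of $y_n$. Comparing the coefficients of the two averages gives
$$|u_n(y)-u_n(y')|\le2\sum_{|x|=n}\omega_x\,|\psi_x(y)-\psi_x(y')|.$$
The number of nonzero terms is uniformly bounded. If instead $|y|=n$ and $|y'|=n-1$, then $|u_n(y)-u_n(y')|\le\omega_y$.

By Step 1, the edges with an endpoint of length at least $n$ therefore contribute at most $C\sum_{|x|=n}\omega_x^2$ to the energy of $u_n|_U$. Since $f$ has finite energy, this tends to zero, and so does their contribution to the energy of $f$. On all other edges the two functions agree. Hence $\mathcal E(u_n|_U-f)\to0$. ∎

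## 4. Proofs of Theorem A and Theorem B

*Proof of Theorem A.* Virtually free groups, including the elementary ones, have property (Q) and conformal dimension zero. So assume that $G$ is not virtually free. If $\operatorname{Confdim}\partial G<2$, then $G$ has property (Q) by Lemma 3.2.

Conversely, let $G$ be cubulated with property (Q). By Linton's theorem [11, Appendix A], it has a finite index subgroup $G_0=\mathbb F\rtimes\mathbb Z$ with $\mathbb F$ free. Write $G_0$ as the free product of a free group and one-ended groups $G_1,\dots,G_r$. Each $G_i$ has property (Q). It is not contained in $\mathbb F$, so it is again an extension of a free group by $\mathbb Z$. Proposition B gives $\operatorname{Confdim}\partial G_i<2$.

Carrasco and Mackay [10] proved that if a hyperbolic group is not virtually free and splits as a graph of groups with elementary edge groups, then its conformal dimension is the maximum of $1$ and the conformal dimensions of the vertex groups. Thus
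$$\operatorname{Confdim}\partial G=\max\{1,\operatorname{Confdim}\partial G_1,\dots,\operatorname{Confdim}\partial G_r\}<2.\qquad∎$$

For Theorem B we need one more lemma. A group is *locally indicable* if each of its nontrivial finitely generated subgroups maps onto $\mathbb Z$.

**Lemma 4.1.** *Let $G$ be as in Theorem B. Then $\bar\chi(W)=b(W)$ for every finitely generated $W\le G$, and $G$ is locally indicable.*

*Proof.* Let $W\ne1$. It is torsion-free and hyperbolic, so it has a finite classifying space. It has cohomological dimension at most two, since $G$ is torsion-free and virtually free-by-cyclic. It is also coherent and virtually special. By [11, Theorem 1.2], a coherent virtually special group of cohomological dimension at most two has vanishing second $\ell^2$-Betti number.

Hence $\chi(W)=-b(W)\le0$. The ordinary Betti numbers then satisfy $b_1(W)=1+b_2(W)-\chi(W)\ge1$. ∎

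The next proof introduces generic coefficients one at a time, until an integer-valued dimension stabilizes. This idea comes from the work of Friedman [13] and Jaikin-Zapirain [16] on free groups; see also [2]. Proposition C is what makes it applicable here. We use the theorem of Jaikin-Zapirain and López-Álvarez [18]: for a locally indicable group $\Gamma$, the $\ell^2$-kernel of any matrix over $\mathbb C\Gamma$ has integer dimension.

*Proof of Theorem B.* We may assume that $G$ is non-elementary and that $U\ne1$. By Theorem A, Proposition C applies to $G$.

Let $A$ be the free abelian group with basis $x_{i,gU}$, where $i\ge1$ and $gU\in G/U$. The group $G$ acts on $A$ by permuting cosets. Put
$$\hat G=A\rtimes G,\qquad\hat V=A\rtimes V,\qquad x_i=x_{i,U}.$$
By Lemma 4.1, $\hat G$ is locally indicable. Since $x_i$ commutes with $U$, there are bounded left-equivariant maps
$$T_i\colon Z(G,\hat G)\to Z(U,\hat G),\qquad T_ic=R_{x_i}\,c|_U.$$
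Let $I_0\subset Z(U,\hat G)$ be the closure of the coboundaries. For $n\ge1$, let $I_n$ be the closed span of the images of $T_1,\dots,T_n$. Then $I_0\subset I_1\subset\cdots$.

**Step 1.** *For some $n\le b(U)$, the space $I_n$ contains the image of every $T_i$.*

Since $G$ is finitely presented, $Z(G,\hat G)$ is the kernel of a matrix over $\mathbb Z\hat G$. So is the kernel of the map $(c_1,\dots,c_n)\mapsto\sum T_ic_i$ on $Z(G,\hat G)^n$. By [18], each $\dim I_n$ is an integer. These integers lie between $1$ and $b(U)+1$, so $I_n=I_{n+1}$ for some $n\le b(U)$.

A permutation of the indices $i>n$ defines an automorphism of $\hat G$ that fixes $G$ and $x_1,\dots,x_n$. The induced unitary operator preserves $I_n$ and permutes the images of the $T_i$ with $i>n$. Since $I_n$ contains one of these images, it contains all of them.

**Step 2.** *For this $n$ we have $I_n=Z(U,\hat G)$.*

Let $c\in Z(G,G)\subset Z(G,\hat G)$. Write $c|_U=c'+c''$, where $c'$ takes values in $\ell^2U$ and $c''$ takes values in $\ell^2(G\setminus U)$. The operator $L_{x_i}R_{x_i}$ moves the unit mass at $g\in G$ to the unit mass at
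$$x_igx_i^{-1}=x_{i,U}\,x_{i,gU}^{-1}\,g.$$
This element equals $g$ when $g\in U$. For $g\notin U$, different pairs $(i,g)$ give different elements. Hence
$$L_{x_i}T_ic=c'+c_i'',$$
where the $c_i''$ are pairwise orthogonal and have the same norm.

All these vectors lie in $I_n$, and their averages converge to $c'$. So $c'\in I_n$. By Proposition C, the cocycles $c'$ obtained in this way are dense in $Z(U,U)$. The left translates of $Z(U,U)$ span a dense subspace of $Z(U,\hat G)$, which proves the claim.

**Step 3.** We pass to the intersections. Let $g_1,\dots,g_m$ represent distinct double cosets $Vg_jU$. Put $U_j=g_jUg_j^{-1}$ and $W_j=V\cap U_j$. The groups $W_j$ are finitely generated by property (Q). Let $P\colon\ell^2\hat G\to\ell^2\hat V$ be restriction; it commutes with right translations by $\hat V$. Define
$$\Theta_j\colon Z(U,\hat G)\to Z(W_j,\hat V),\qquad(\Theta_jc)(w)=PR_{g_j}\,c(g_j^{-1}wg_j).$$
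These maps are bounded and take coboundaries to coboundaries.

We claim that $\Theta=(\Theta_1,\dots,\Theta_m)$ has dense image. Fix $j$ and $v\in\hat V$, and consider the cocycles with values in $\ell^2(vg_jU)$. The set $vg_jUg_k^{-1}\cap\hat V$ is empty for $k\ne j$, and it equals $vW_j$ for $k=j$. So on these cocycles $\Theta_k$ vanishes for $k\ne j$. Up to translations, $\Theta_j$ is the restriction of Dirichlet functions from $U_j$ to $W_j$.

This restriction has dense image by Proposition C, because restriction from $G$ to $W_j$ factors through it. Thus the closure of the image of $\Theta$ contains the summand of $Z(W_j,\hat V)$ belonging to each coset $vW_j$. The claim follows.

**Step 4.** The element $y_{ij}=g_jx_ig_j^{-1}\in A$ commutes with $W_j$. So there is a bounded $\hat V$-equivariant map
$$\Psi\colon\bar H(V,\hat V)^n\to\bigoplus_{j=1}^m\bar H(W_j,\hat V),\qquad\Psi(c_1,\dots,c_n)=\Bigl(\sum_{i=1}^nR_{y_{ij}}\,c_i|_{W_j}\Bigr)_j.$$
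For $c\in Z(G,\hat G)$, the cocycle identity gives
$$R_{g_j}c(g_j^{-1}wg_j)=c(w)+R_wc(g_j)-c(g_j).$$
Therefore $\Theta_jT_ic$ and $R_{y_{ij}}(Pc)|_{W_j}$ differ by a coboundary. It follows that the image of $\Psi$ contains the classes of all the cocycles $\Theta\bigl(\sum_{i\le n}T_ic_i\bigr)$. By Steps 2 and 3, these classes are dense.

Taking dimensions over $\hat V$, we obtain
$$\sum_{j=1}^mb(W_j)\le n\,b(V)\le b(U)\,b(V).$$
This holds for every finite set of double cosets, and Lemma 4.1 completes the proof. ∎

**Corollary 4.2 (Corollary 1 of the Introduction).** *If a finitely generated group $G'$ is quasi-isometric to a cubulated group $G$ with property (Q), then $G'$ has property (Q).*

*Proof.* The group $G'$ is word hyperbolic. In the non-elementary case its boundary is quasisymmetric to $\partial G$. By Theorem A, $\operatorname{Confdim}\partial G'=\operatorname{Confdim}\partial G<2$. The "if" part of Theorem A, which needs no cubulation, now applies to $G'$. ∎

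**Corollary 4.3 (Corollary 2 of the Introduction).** *A one-relator group $G$ with relator $w\ne1$ is word hyperbolic with $\operatorname{Confdim}\partial G<2$ exactly when $\pi(w)\ne2$. If $\pi(w)\ge3$, it satisfies the inequality of Theorem B.*

*Proof.* Linton [22] proved that $G$ is word hyperbolic with property (Q) if and only if $\pi(w)\ne2$. Such a group is cubulated, by Wise [29] when $\pi(w)=1$ and by Linton [21] when $\pi(w)\ge3$. Theorem A gives the first statement. If $\pi(w)\ge3$, then $w$ is not a proper power, so $G$ is torsion-free and Theorem B applies. ∎

**Corollary 4.4 (Corollary 3 of the Introduction).** *If $G$ is a torsion-free cubulated group with property (Q), then $G^{\mathbb Q}$ satisfies the inequality of Theorem B.*

*Proof.* By the proof of [19, Corollary 3.5], $G^{\mathbb Q}$ is the union of a chain $G=G_0\le G_1\le\cdots$ of torsion-free groups with property (Q). Each $G_{i+1}$ is an amalgam of $G_i$ and $\mathbb Z$ over a cyclic subgroup. By Wise's hierarchy theorem [29], a hyperbolic amalgam of virtually compact special hyperbolic groups over a quasiconvex subgroup is virtually compact special. So every $G_i$ is cubulated.

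Two finitely generated subgroups and finitely many representatives of distinct double cosets all lie in one $G_i$. Theorem B, applied to $G_i$, bounds the corresponding finite partial sum. The inequality follows. ∎
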